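\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\IP}{\mathbb P}\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\GG}{\mathcal G}\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}\newcommand{\PP}{\mathcal P}\newcommand{\EE}{\mathcal E}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Leb}{Leb}\DeclareMathOperator{\Ran}{Ran}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The Kaplan--Yorke and Pesin formulas for the 2D Navier--Stokes system with degenerate noise}
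\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Navier--Stokes system on the two-dimensional torus, driven by a white noise that may act on as few as four Fourier modes. For every viscosity, we prove that the entropy of the random flow is the sum of its positive Lyapunov exponents. We also prove that, unless the top exponent is zero, the law of the velocity conditioned on the noise is exact dimensional, with the dimension predicted by Kaplan and Yorke. Both formulas follow from an abstract theorem on smooth random dynamical systems in a Hilbert space, whose main hypothesis is the approximate controllability of the linearised two-point motion. The proof turns the controllability method of Kuksin, Nersesyan and Shirikyan into a transversality estimate, with the help of Yomdin's reparametrisations.

\smallskip\noindent
{\bf AMS subject classifications:} 35Q30, 37A35, 37C45, 37H15, 37L30, 37L55, 60H15

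\smallskip\noindent
{\bf Keywords:} Navier--Stokes system, Kaplan--Yorke conjecture, entropy formula, Lyapunov exponents, sample measures, approximate controllability
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Two formulas are routinely used to measure the complexity of a chaotic flow through its Lyapunov exponents $\lambda_1\ge\lambda_2\ge\cdots$; see~\cite{ER85}. Pesin's formula says that the entropy is the sum of the positive exponents. The conjecture of Kaplan and Yorke~\cite{KY79} says that the natural invariant measure typically has dimension
\begin{equation}\label{KY}
D=k+\frac{\lambda_1+\dots+\lambda_k}{|\lambda_{k+1}|},\qquad
k=\max\{j:\lambda_1+\dots+\lambda_j>0\},
\end{equation}
where one sets $D=0$ if $\lambda_1<0$, and $D=k$ if $\lambda_{k+1}=-\infty$. Either formula may fail for an individual deterministic system. Ledrappier and Young~\cite{LY88a,LY88b} proved in 1988 that both hold for sufficiently random diffeomorphisms of a compact manifold. For the equations of fluid motion, as far as we know, only upper bounds have been established. In this article we prove the equalities for the randomly forced Navier--Stokes system.

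Let $H$ be the space of square-integrable divergence-free vector fields with zero mean on $\T^2=\R^2/2\pi\Z^2$. Let $A$ be the Stokes operator, let $B(u,v)$ be the Leray projection of $\langle u,\nabla\rangle v$, and write $B(u)=B(u,u)$. The equation is
\begin{equation}\label{NS}
\dd u+\bigl(\nu Au+B(u)\bigr)\dd t=f_0\,\dd t+\sum_{i=1}^df_i\,\dd W_i .
\end{equation}
Here $f_0,\dots,f_d\in H$ are smooth and the $W_i$ are independent Brownian motions. We assume that the span of $f_1,\dots,f_d$ contains the four fields
\begin{equation}\label{modes}
l^\bot\cos\langle l,x\rangle,\quad l^\bot\sin\langle l,x\rangle,\qquad l\in\{(1,0),(1,1)\},\quad l^\bot=(-l_2,l_1).
\end{equation}

Let $\mu$ be an ergodic stationary measure of the Markov chain $u(0),u(1),\dots$. Such a measure exists, and in the setting of Hairer and Mattingly~\cite{HM06,HM08} it is unique. Fix a realisation $\omega$ of the noise, distribute the velocity according to $\mu$ at time $-n$, and let it evolve up to time $0$. As $n\to\infty$, the resulting measures converge to the {\it sample measure\/} $\mu_\omega$. It is the random counterpart of the natural measure on an attractor. The Lyapunov exponents $\lambda_j$ and the entropy $h(\mu)$ of the random flow are recalled in Section~\ref{s1.1}.

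\begin{theorem}\label{MT}
Under the above hypotheses, the following assertions hold for any $\nu>0$.
\begin{itemize}
\item[\bf(a)] The entropy is given by $h(\mu)=\sum_j\max(\lambda_j,0)$.
\item[\bf(b)] If $\lambda_1\ne0$, then for almost every $\omega$ and $\mu_\omega$-almost every $u\in H$,
\begin{equation}\label{dim}
\lim_{r\to0}\frac{\log\mu_\omega(B_H(u,r))}{\log r}=D .
\end{equation}
\end{itemize}
\end{theorem}

In particular, $D$ is the Hausdorff dimension of $\mu_\omega$. The noise may be arbitrarily weak, and exponents other than the first are allowed to vanish. We do not determine the dimension when $\lambda_1=0$. Nor do we determine the sign of $\lambda_1$. It is expected to be positive for small $\nu$, and this has been proved for Galerkin truncations in~\cite{BP24}.

Let us compare the theorem with earlier work. That $D$ bounds the dimension of an invariant measure from above was shown by Ledrappier~\cite{Le81} in finite dimension. Upper bounds of this type in infinite dimension are due to Constantin and Foias~\cite{CF85} for the Navier--Stokes attractor, to Thieullen~\cite{Th87} for entropy and dimension of invariant measures, and to Debussche~\cite{De98} for random attractors. Li and Shu~\cite{LS13} and Blumenthal and Young~\cite{BY17} showed, under suitable hypotheses, that Pesin's formula in infinite dimension is equivalent to the SRB property. These results do not say whether a given equation has either property. The recent papers~\cite{LLL26,PR26} study unique ergodicity of projective processes over the stochastic Navier--Stokes flow. The results closest to ours are those of~\cite{LY88a,LY88b}. They use a stationary measure that is absolutely continuous with respect to the Riemannian volume, and the smooth ergodic theory of invertible maps. For~\eqref{NS}, there is no reference volume, the flow cannot be reversed, and the noise acts directly on finitely many modes only.

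\subsubsection*{Origin of the method}
Our starting point is the idea by which Kuksin, Nersesyan and Shirikyan~\cite{KNS} proved mixing for PDEs with bounded degenerate noise. If a path of the noise is irregular enough ({\it observable\/}), then the equation linearised along it is approximately controllable. By compactness, finitely many coordinates of the noise suffice to produce the required displacements, and these coordinates have a density. In~\cite{KNS}, this is used to bring two trajectories together. We apply it to a pair of trajectories driven by the {\it same\/} noise, and use it to bound the probability that they come together. An essential point is that observability is a property of the path alone, so that it serves all pairs at once.

Several other ingredients are borrowed. The covering argument goes back to~\cite{DO80,Le81}, and the passage from transversality to dimension by means of energy integrals is as in~\cite{Fa88}. The reparametrisation technique is due to Yomdin and Gromov~\cite{Yo87,Gr87}; Burguet~\cite{Bu20} used it to bound entropy from below in finite dimension. The pathwise bracket argument is in the spirit of~\cite{MP06,KNS}, with a notion of roughness taken from~\cite{FS13}. The use of diagonal commutators in Section~\ref{s4.3} follows~\cite{BP24}.

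\medskip
Section~\ref{s1} states the abstract theorem and explains its mechanism. Section~\ref{s2} contains the proof, apart from two auxiliary results that are postponed to Section~\ref{s3}. In Section~\ref{s4}, we verify the hypotheses for~\eqref{NS}.

\subsubsection*{Notation and conventions}
We write $B_H(u,r)$ for a closed ball in $H$, $x^+=\max(x,0)$, and $I=(0,1)$. The singular values of a compact operator $T$ are $\sigma_1(T)\ge\sigma_2(T)\ge\cdots$. For a smooth map $g$ from an open subset of $\R^q$ to a Hilbert space and a fixed integer $s$, we set
$$
\Jac g=\det(Dg^*Dg)^{1/2},\qquad [g]=\max_{1\le i\le s}\sup\|D^ig\| .
$$
The {\it maximal inequality\/} is the bound $\IP\{\sup_n n^{-1}(\zeta_1+\dots+\zeta_n)>b\}\le b^{-1}\E\zeta_1$, valid for any stationary sequence $\zeta_i\ge0$.

\section{Entropy and dimension for random dynamical systems}\label{s1}

\subsection{Setting of the problem}\label{s1.1}
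Consider a separable Hilbert space $H$, a separable Banach space $E$, and the system
\begin{equation}\label{RDS}
u_t=S(u_{t-1},\eta_t),\qquad t\in\Z,
\end{equation}
where $S:H\times E\to H$ and the $\eta_t$ are independent random variables in $E$ with the same law $\ell$. We fix a stationary measure $\mu$ and impose four conditions.

\begin{description}
\item[(H$_1$) Regularity.] {\sl The map $S$ is infinitely Fr\'echet differentiable, and the operators $D_uS(u,\eta)$ are compact.}

\item[(H$_2$) Ergodicity and integrability.] {\sl The measure $\mu$ is ergodic. For each $s\ge1$, there is a Borel function $R_s:H\times E\to[1,\infty)$ such that $\log R_s\in L^1(\mu\otimes\ell)$ and}
$$
\|D_u^iS(v,\eta)\|\le R_s(u,\eta)\quad\text{for } 1\le i\le s,\ \|v-u\|\le R_s(u,\eta)^{-1}.
$$

\item[(H$_3$) Approximate controllability of the linearised pair.] {\sl There is a Borel set $E_0\subset E$ with $\ell(E_0)=1$ such that the following holds for all $\eta\in E_0$ and $u,u'\in H$. The operator $D_\eta S(u,\eta)$ has dense image in $H$, and if $S(u,\eta)\ne S(u',\eta)$, then $(D_\eta S(u,\eta),D_\eta S(u',\eta))$ has dense image in $H\times H$.}

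\item[(H$_4$) Decomposability of the noise.] {\sl The measure $\ell$ is the law of $\sum_j\xi_je_j$, where $\{e_j\}$ is a Schauder basis of $E$ and the $\xi_j$ are independent real random variables, each having a bounded density.}
\end{description}

Let $(u_t,\eta_t)_{t\in\Z}$ be the stationary solution of~\eqref{RDS} in which $u_t$ has law $\mu$ and $(\eta_j)_{j>t}$ is independent of $(u_j,\eta_j)_{j\le t}$. We write $\omega=(\eta_t)_{t\in\Z}$, denote by $\theta$ the shift of $\omega$, and set $S_\omega^n=S(\cdot,\eta_n)\circ\dots\circ S(\cdot,\eta_1)$. The {\it sample measure\/} $\mu_\omega$ is the conditional law of $u_0$ given $\omega$. By the martingale convergence theorem,
\begin{equation}\label{pullback}
(S^n_{\theta^{-n}\omega})_*\mu\rightharpoonup\mu_\omega\quad\text{almost surely}.
\end{equation}

For a finite Borel partition $\PP$ of $H$, let $\PP_\omega^n=\bigvee_{t=0}^{n-1}(S_\omega^t)^{-1}\PP$. The {\it entropy\/} is
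$$
h(\mu)=\sup_\PP\lim_{n\to\infty}\frac1n\,\E\,\mathsf H_\mu(\PP^n_\omega),
$$
where $\mathsf H_\mu$ is the Shannon entropy of a partition; see~\cite{Ki86}.

Set $T_n=DS^n_\omega(u_0)$. We use the multiplicative ergodic theorem for compact operators~\cite{Ru82} in the following form. There are constants $\lambda_1\ge\lambda_2\ge\cdots$ in $[-\infty,\infty)$, tending to $-\infty$, such that almost surely
\begin{equation}\label{MET1}
n^{-1}\log\sigma_j(T_n)\to\lambda_j\quad\text{for all } j\ge1 .
\end{equation}
If $\lambda_K>\lambda_{K+1}$, there is an orthogonal projection $\pi_K$ of rank $K$, depending measurably on $(u_0,\eta_1,\eta_2,\dots)$, such that almost surely
\begin{equation}\label{MET2}
\limsup_{n\to\infty}n^{-1}\log\|T_n(1-\pi_K)\|\le\lambda_{K+1}.
\end{equation}
We write $\Lambda_K=\lambda_1+\dots+\lambda_K$.

\subsection{Main result and an example}

\begin{theorem}\label{t1}
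Let {\rm(H$_1$)--(H$_4$)} hold. Then $h(\mu)=\sum_j\lambda_j^+$. If, in addition, $\lambda_1\ne0$, then~\eqref{dim} holds for almost every $\omega$ and $\mu_\omega$-almost every $u$, with $D$ defined by~\eqref{KY}.
\end{theorem}

\begin{example}[Navier--Stokes system]\label{ex}
Let $E$ be the space of continuous paths $W:[0,1]\to\R^d$ with $W(0)=0$, let $\ell$ be the Wiener measure, and let $S(u_0,W)$ be the value at time $1$ of the solution of~\eqref{NS} issued from $u_0$. We show in Section~\ref{s4} that (H$_1$)--(H$_4$) hold. Theorem~\ref{MT} is therefore a particular case of Theorem~\ref{t1}.
\end{example}

\subsection{Controllability as a source of transversality}
This subsection is informal and is not used in the proofs. To bound the dimension from below, we must show that two trajectories with the same noise are $r$-close with probability at most about $r^D$. Let us go back, say by $t$ steps, to the last moment when they were far apart. By (H$_3$) and (H$_4$), the noise acting at that moment gives a joint density to any finite collection of their coordinates. The subsequent dynamics multiplies $K$-dimensional volumes by $e^{t\Lambda_K}$. One thus expects the probability to be at most $r^Ke^{-t\Lambda_K}$. Taking the best $K$ and the worst $t$ gives exactly $r^D$.

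There are two obstacles. First, approximate controllability does not allow us to move one point while keeping the other fixed. We move both, in a family of dimension $2K$, and compensate for the extra $K$ dimensions by a sharp count of the possible trajectories of the first point.

Second, the event we are estimating is very rare, so that we cannot discard a set of pairs merely because its probability is small. All exceptional sets must be defined in terms of a single trajectory. This is possible because $E_0$ does not depend on the pair. However, the two points may separate at exceptional times, and the family may then fold. Yomdin's technique shows that the number of folds grows at an arbitrarily small exponential rate.

\section{Proof of the main result}\label{s2}

\subsection{General scheme}\label{s2.1}
The proof rests on a covering estimate for one trajectory and a transversality estimate for two. We state them here and deduce Theorem~\ref{t1} in Section~\ref{s2.2}.

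Let $\cA$ be the set of $a>0$ such that $-a$ is not a Lyapunov exponent. For $a\in\cA$, put
$$
K(a)=\#\{j:\lambda_j>-a\},\qquad P(a)=\sum_j(\lambda_j+a)^+=\Lambda_{K(a)}+aK(a).
$$
We fix a finite set $\cA_0\subset\cA$ and a number $\e\in(0,\frac14)$ so small that
$$
a':=a-(1+a)\e>0\quad\text{for } a\in\cA_0,
$$
and we set $s=\lceil1/\e\rceil$. Three kinds of constants will appear:
\begin{itemize}
\item $O(\e)$ is a quantity bounded by $\e$ times a number depending only on $\cA_0$ and the exponents;
\item $c\ge1$ depends only on $s$ and the integers $K(a)$, $a\in\cA_0$;
\item $C\ge1$ may depend on all the fixed parameters, but not on $\omega$ or on the variables $n,N,r$ introduced below.
\end{itemize}

\subsubsection*{Blocks and coverings}
Let $m$ be a large integer. A {\it block\/} is a point $(u_0,\eta_1,\dots,\eta_m)\in H\times E^m$. By (H$_2$) and the chain rule, the $i^{\rm th}$ derivative of $S_\omega^m$, $i\le s$, is bounded by $\prod_{t=1}^m(cR_s(u_{t-1},\eta_t))^i$ on the ball of radius $\prod_{t=1}^mR_s(u_{t-1},\eta_t)^{-1}$ about $u_0$. Setting
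$$
\kappa=m+\Bigl\lceil s\sum_{t=1}^m\log\bigl(cR_s(u_{t-1},\eta_t)\bigr)\Bigr\rceil,
$$
we obtain
\begin{equation}\label{kappa}
\|D^iS_\omega^m(v)\|\le e^{\kappa}\quad\text{for }1\le i\le s,\ \|v-u_0\|\le e^{-\kappa}.
\end{equation}
A block is called {\it regular\/} if $\kappa\le m^2$, $\|T_m\|\le M:=e^{m(\lambda_1^++1)}$, and
\begin{equation}\label{regular}
\sigma_{K+1}(T_m)\le\tfrac18e^{-am},\qquad
\prod_{j=1}^K\bigl(1+8Ke^{am}\sigma_j(T_m)\bigr)\le e^{m(P(a)+\e)}
\end{equation}
for all $a\in\cA_0$, where $K=K(a)$. The {\it defect\/} $\beta$ of a block is $0$ if the block is regular and $\kappa$ otherwise. Thus, a non-zero defect is an integer not smaller than $m$.

By~\eqref{MET1}, a block is regular with probability tending to $1$ as $m\to\infty$. The variables $\kappa/m$ are uniformly integrable, and hence $\E\beta=o(m)$. We fix $m\ge1/\e$ so large that $\E\beta\le\e^4m$ and that each of the finitely many constants $c$ used below is at most $e^{\e m}$. We then fix $\delta>0$ such that
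\begin{equation}\label{delta}
6\bigl(1+K(a)\bigr)\delta\le e^{-m^2-am}\quad\text{for } a\in\cA_0 .
\end{equation}

Let $\beta_i$ be the defect of the block starting at time $(i-1)m$. Given the noise $\eta_1,\eta_2,\dots$, we say that $u_0$ is {\it tame\/} if
$$
\beta_1+\dots+\beta_n\le\e mn\quad\text{for all } n\ge1 .
$$
By the maximal inequality, this has probability at least $1-\e^3$. The next result is established in Section~\ref{s3.1}.

\begin{proposition}\label{cover}
Let $a\in\cA_0$, $\rho_0\in(0,\delta]$, and let $Y\subset H$ be compact. For any $\omega$ and $n\ge1$, the set of tame points of $Y$ can be partitioned into at most $Ce^{mn(P(a)+3\e)}$ Borel sets $Z$ such that $\beta_1,\dots,\beta_n$ are constant on $Z$ and
$$
\diam S_\omega^{im}(Z)\le\rho_0e^{-a'mi}\quad\text{for } 0\le i\le n .
$$
\end{proposition}

\subsubsection*{Good indices and the two-point estimate}
Assume now that $\lambda_1>0$, so that $K(a)\ge1$. Choose compact sets $X\subset H$ and $\KK\subset E_0$, norm-compact sets $\Pi_a$ of orthogonal projections of rank $K(a)$, and an integer $n_1$. An index $i$ is {\it good\/} for a trajectory if:
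\begin{itemize}
\item[\bf(i)] $u_{im-1}\in X$ and $\eta_{im}\in\KK$;
\item[\bf(ii)] $u_{im}$ is tame for the noise $\eta_{im+1},\eta_{im+2},\dots$;
\item[\bf(iii)] for each $a\in\cA_0$ and $K=K(a)$, the projection $\pi=\pi_K(u_{im},\eta_{im+1},\dots)$ belongs to $\Pi_a$, and for all $n\ge n_1$ the operator $T=DS^{mn}_{\theta^{im}\omega}(u_{im})$ satisfies
\begin{equation}\label{good}
\|T(1-\pi)\|\le e^{-amn},\quad \sigma_K(T)\ge ne^{-amn},\quad
\prod_{j=1}^K\sigma_j(T)\ge e^{mn(\Lambda_K-\e)} .
\end{equation}
\end{itemize}
Other indices are {\it bad}. Recall that $\lambda_{K+1}<-a<\lambda_K$. By~\eqref{MET1}, \eqref{MET2} and the inner regularity of measures on Polish spaces, we can choose $X,\KK,\Pi_a,n_1$ so that a given index is bad with probability at most $\e^2$.

Let $\GG_N$ be the event that the index $0$ is good and that, for each $n\in[1,N]$, at most $\e n$ of the indices $N-n+1,\dots,N$ are bad. In particular, $N$ is good on $\GG_N$. The maximal inequality, applied backwards in time, gives
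\begin{equation}\label{GN}
\IP(\GG_N)\ge1-2\e .
\end{equation}
Note that $\GG_N$ is determined by $u_{-1},\eta_0,\eta_1,\dots$.

We now introduce two trajectories. Let $(x_{-1},\eta_0)$ and $(y_{-1},\eta_0')$ have law $\mu\otimes\ell$ and be independent of each other and of $(\eta_t)_{t\ge1}$. Put
$$
x_0=S(x_{-1},\eta_0),\quad y_0=S(y_{-1},\eta_0'),\quad x_t=S^t_\omega(x_0),\quad y_t=S^t_\omega(y_0).
$$
Given $(\eta_t)_{t\ge1}$, these trajectories are independent and identically distributed. Let $\GG_N^2$ be the event that $\GG_N$ occurs for both. For an integer $n_0\le N$, let $\tau$ be the largest index $i\in[1,N-n_0]$ that is good for both trajectories and satisfies $\|x_{im}-y_{im}\|\ge\delta$. If there is no such index, we set $\tau=0$.

\begin{theorem}\label{twopoint}
There are $n_0$ and $C$ such that, for $a\in\cA_0$, $K=K(a)$, $n_0\le n\le N$, and $0<r\le1$,
\begin{equation}\label{key}
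\IP\bigl(\GG_N^2,\ \tau=N-n,\ \|x_{Nm}-y_{Nm}\|\le r\bigr)\le C\,r^{K-O(\e)}e^{-mn(\Lambda_K-O(\e))}.
\end{equation}
\end{theorem}

\subsection{Reduction to the covering and two-point estimates}\label{s2.2}
We derive Theorem~\ref{t1} from Proposition~\ref{cover} and Theorem~\ref{twopoint}.

\smallskip
{\it Step 1. Upper bound for the dimension.} Take $\cA_0=\{a\}$, $\rho_0=\delta$, and a compact set $Y$ with $\mu(Y)\ge1-\e$. Let $G_n$ be the event that $u_{-mn}$ belongs to $Y$ and is tame for the subsequent noise. On $G_n$, the point $u_0$ lies in one of $\NN_n=Ce^{mn(P(a)+3\e)}$ sets which depend only on $\omega$ and have diameter at most $r_n=e^{-a'mn}$. If such a set contains a point $u$ with $\mu_\omega(B_H(u,r_n))\le n^{-2}\NN_n^{-1}$, then the measure of its closure satisfies the same bound. Therefore
$$
\IP\bigl(G_n,\ \mu_\omega(B_H(u_0,r_n))\le n^{-2}\NN_n^{-1}\bigr)\le n^{-2}.
$$
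By the Borel--Cantelli lemma, $\mu_\omega(B_H(u_0,r_n))>n^{-2}\NN_n^{-1}$ for all large $n$ such that $G_n$ occurs. By Birkhoff's theorem, almost surely on $G_0$ these integers $n$ have a positive density, so that the ratio of consecutive ones tends to $1$. Hence, with probability at least $1-2\e$,
$$
\limsup_{r\to0}\frac{\log\mu_\omega(B_H(u_0,r))}{\log r}\le\frac{P(a)+3\e}{a'} .
$$
Letting $\e\to0$, we see that the upper limit is almost surely at most $P(a)/a$. If $\lambda_1<0$, then $P(a)=0$ for small $a$. If $\lambda_1>0$, then $P(a)/a\to D$ as $a\to|\lambda_{k+1}|\in(0,\infty]$.

\smallskip
{\it Step 2. Lower bound for the dimension.} Let $\lambda_1>0$. We claim that, for a suitable $\cA_0$ and all small $\e$,
\begin{equation}\label{corr}
\IP\bigl(\GG_N^2,\ \|x_{Nm}-y_{Nm}\|\le r\bigr)\le Cr^{D-O(\e)}\quad\text{for } N\ge n_0,\ 0<r\le1 .
\end{equation}
If $\lambda_{k+1}=-\infty$, we take $a$ with $K(a)=k=D$ and sum~\eqref{key} over $n$, using that $\Lambda_k>0$. Otherwise, put $\lambda=-\lambda_{k+1}>0$. Take $\cA_0=\{a_1,a_2\}$, where $a_1<\lambda<a_2$ and $-\lambda$ is the only value of the exponents in $[-a_2,-a_1]$. The integers $K_i=K(a_i)$ satisfy $K_1<D\le K_2$ and $\Lambda_{K_i}=\lambda(D-K_i)$. Thus,
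$$
r^{K_i}e^{-mn\Lambda_{K_i}}=r^D\bigl(re^{\lambda mn}\bigr)^{K_i-D}.
$$
We use~\eqref{key} with $K_2$ when $re^{\lambda mn}\le1$ and with $K_1$ for the remaining $n$. Summation over $n$ gives~\eqref{corr}.

Fix $\alpha\in(0,D)$ and take $\e$ so small that the exponent in~\eqref{corr} exceeds $\alpha$. Consider the random measure $\IP(\GG_N,\,x_{Nm}\in\cdot\mid\eta_1,\eta_2,\dots)$, and let $\nu^N_\omega$ be this measure evaluated at $\theta^{-Nm}\omega$. Write $\mathcal I(\nu)=\iint\|x-y\|^{-\alpha}\nu(\dd x)\nu(\dd y)$. By~\eqref{GN} and~\eqref{corr},
$$
\nu_\omega^N\le(S^{Nm}_{\theta^{-Nm}\omega})_*\mu,\qquad \E\,\nu^N_\omega(H)\ge1-2\e,\qquad \sup_{N\ge n_0}\E\,\mathcal I(\nu_\omega^N)<\infty .
$$
If $b>0$ is small enough, Fatou's lemma shows that
$$
\Delta(\omega)=\liminf_{N\to\infty}\bigl(1-\nu_\omega^N(H)+b\,\mathcal I(\nu_\omega^N)\bigr)
$$
has mean value at most $3\e$.

Let $Z\subset H$ have zero $\alpha$-dimensional Hausdorff measure. For any $\gamma>0$, it is contained in an open set $U$ which is a disjoint union of Borel sets $V_i$ with $\sum_i(\diam V_i)^\alpha\le\gamma$. For any finite measure $\nu$, we have $\nu(V_i)^2\le(\diam V_i)^\alpha\mathcal I(\nu|_{V_i})$ when $\mathcal I(\nu)<\infty$. The Cauchy--Schwarz inequality then gives
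$$
\nu(U)\le(\gamma\,\mathcal I(\nu))^{1/2}\le b\,\mathcal I(\nu)+\gamma/b .
$$
Since $U$ is open, \eqref{pullback} implies that $\mu_\omega(U)\le\Delta(\omega)+\gamma/b$. We let $\gamma\to0$ and then $\e\to0$ along a sequence. It follows that, almost surely, every such set $Z$ is $\mu_\omega$-negligible.

Now take $\alpha'<\alpha$, and let $Z$ be the set of points $u$ such that $\mu_\omega(B_H(u,r))\ge r^{\alpha'}$ for some arbitrarily small $r$. Given $r_0>0$, Vitali's covering lemma provides disjoint balls of this kind, with radii $r_i\le r_0$, whose fivefold enlargements cover $Z$. As $\sum_ir_i^\alpha\le r_0^{\alpha-\alpha'}$, the set $Z$ has zero $\alpha$-dimensional Hausdorff measure and is therefore $\mu_\omega$-negligible. Since $\alpha'<D$ is arbitrary, the lower limit in~\eqref{dim} is at least $D$. For $\lambda_1<0$ this bound is trivial, and~\eqref{dim} is proved.

\smallskip
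{\it Step 3. Upper bound for the entropy.} Let $\PP$ have $p$ atoms, and let $\cA_0$ and $Y$ be as in Step~1. The {\it name\/} of a block is the list of the atoms containing $u_0,\dots,u_{m-1}$. By Lusin's theorem, there are a compact set $\mathcal B$ of blocks, of probability at least $1-\e$, and a number $\rho_0\in(0,\delta]$ with the following property. Two blocks in $\mathcal B$ have the same name whenever they have the same noise and $\rho_0$-close initial points.

Fix $\omega$ and apply Proposition~\ref{cover}. If $u$ is a tame point of $Y$, its atom in $\PP_\omega^{mn}$ is determined by the set $Z$ containing it, the list of its first $n$ blocks that lie outside $\mathcal B$, and the names of those blocks. For the other points, there are at most $p^{mn}$ possibilities. Subadditivity of entropy gives
$$
\E\,\mathsf H_\mu(\PP_\omega^{mn})\le C+mn(P(a)+3\e)+n\log2+3\e mn\log p .
$$
We divide by $mn$ and let successively $n\to\infty$, $\e\to0$, and $a\to0$. The result is $h(\mu)\le\sum_j\lambda_j^+$.

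\smallskip
{\it Step 4. Lower bound for the entropy.} We may assume that $\lambda_1>0$. Take $\cA_0=\{a\}$ with $a$ so small that $\Lambda_K=\sum_j\lambda_j^+$ for $K=K(a)$. Let $\PP$ consist of the complement of the compact set $S(X\times\KK)$ and of finitely many subsets of that set, each of diameter less than $\delta$. For an atom $Z$ of $\PP^{Nm+1}_\omega$, put $p_Z=\IP(\GG_N,\,x_0\in Z\mid\eta_1,\eta_2,\dots)$.

If $\GG_N^2$ occurs and $x_0,y_0$ lie in the same atom, then $\tau=0$ and $\|x_{Nm}-y_{Nm}\|\le1$. Hence~\eqref{key} yields
$$
\E\sum_Zp_Z^2\le Ce^{-mN(\Lambda_K-O(\e))}.
$$
Conditioning on the indicator of $\GG_N$ does not increase entropy, and therefore $\mathsf H_\mu(\PP_\omega^{Nm+1})\ge-\sum_Zp_Z\log p_Z-1$. With $g=\IP(\GG_N)$, Jensen's inequality gives, for small $\e$,
$$
\E\,\mathsf H_\mu(\PP_\omega^{Nm+1})\ge-g\log\Bigl(g^{-1}\E\sum_Zp_Z^2\Bigr)-1\ge(1-2\e)mN\bigl(\Lambda_K-O(\e)\bigr)-C .
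$$
Letting $N\to\infty$ and then $\e\to0$, we obtain $h(\mu)\ge\Lambda_K$. Theorem~\ref{t1} follows. \qed

\subsection{Proof of Theorem~\ref{twopoint}}
We need the following version of Yomdin's lemma, which is proved in Section~\ref{s3.2}.

\begin{lemma}\label{yomdin}
Let $g$ be a $C^s$ map from $I^q$ to a Hilbert space such that $[g]\le L$, where $L\ge1$. Then the set $\{\|g\|\le1\}$ is covered by the images of at most $cL^{q/s}$ maps $\psi:I^q\to I^q$ of class $C^s$ with $[g\circ\psi]\le1$. The constant $c$ depends only on $q$ and $s$.
\end{lemma}

We also use {\it subdivision by a factor\/} $R\ge1$. This means covering $I^q$ by at most $(2R)^q$ open subcubes of side $1/R$ and parametrising each of them affinely by $I^q$. It divides $[g]$ by at least $R$.

Fix $a\in\cA_0$, and put $K=K(a)$, $q=2K$, $t=(N-n)m$, and $\rho=e^{-a'mn}$.

\smallskip
{\it Step 1. Reduction to finitely many coordinates of the noise.} Suppose first that $n<N$. Set $\Sigma(x,y,\eta)=(S(x,\eta),S(y,\eta))$ and consider the compact set
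$$
\mathcal Z=\bigl\{(x,y,\eta,\pi,\pi')\in X^2\times\KK\times\Pi_a^2:\ \|S(x,\eta)-S(y,\eta)\|\ge\delta\bigr\}.
$$
By (H$_3$), at each point of $\mathcal Z$ the vectors $(\pi\oplus\pi')D_\eta\Sigma\,e_j$, $j\ge1$, span the $q$-dimensional space $\Ran\pi\times\Ran\pi'$. Some $q$ of them are thus linearly independent, and this is an open condition. By compactness, there is a finite family of $q$-element sets of indices such that, at each point of $\mathcal Z$, one set $J$ of this family satisfies
\begin{equation}\label{nondeg}
\Bigl\|(\pi\oplus\pi')D_\eta\Sigma\sum_{j\in J}\zeta_je_j\Bigr\|\ge C^{-1}|\zeta|\quad\text{for all }\zeta\in\R^J .
\end{equation}
On the event in~\eqref{key}, we have $(x_{t-1},y_{t-1},\eta_t,\pi,\pi')\in\mathcal Z$, where $\pi,\pi'$ are the projections attached by (iii) to the two trajectories at time $t$. It is enough to estimate the part of that event on which~\eqref{nondeg} holds for a given $J$.

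If $n=N$, we argue in the same way with $\Sigma=(S(x,\eta),S(y,\eta'))$, the noise $(\eta_0,\eta_0')\in\KK^2$, and the vectors $(e_j,0)$, $(0,e_j)$. In this case the first part of (H$_3$) suffices, and no condition on the distance is needed.

Let $\xi\in\R^q$ be the coordinates with indices in $J$ of the noise at time $t$. We freeze all the other independent variables. Then
$$
z_j(\xi)=\bigl(x^j(\xi),y^j(\xi)\bigr):=(x_{t+jm},y_{t+jm}),\qquad 0\le j\le n,
$$
are smooth functions of $\xi$. Let $\Xi$ be the set of those $\xi$ for which the event under study occurs. By (H$_4$) and Fubini's theorem, it suffices to bound $\Leb(\Xi)$ by the right-hand side of~\eqref{key}. We may assume that $\Xi$ is not empty. Since $X$ and $\KK$ are compact, $\Xi$ lies in a fixed open cube on which $[z_0]\le C$.

We shall compare lower and upper bounds for the integral over $\Xi$ of the Jacobian of
$$
\Phi=\tfrac12\bigl(\rho^{-1}x^n,\ r^{-1}(y^n-x^n)\bigr):\R^q\to H\times H .
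$$

{\it Step 2. Lower bound for the Jacobian.} Fix $\xi\in\Xi$, and let $T,T'$ be the operators in~\eqref{good} for the two trajectories. By~\eqref{nondeg}, the map $G=(\pi\oplus\pi')Dz_0(\xi)$ is an isomorphism onto $\Ran\pi\times\Ran\pi'$, and $\|G^{-1}\|\le C$. Hence
$$
Dz_0(\xi)\,G^{-1}(v,v')=(v+w,v'+w'),
$$
where $w\in\ker\pi$ and $w'\in\ker\pi'$ are linear in $(v,v')$, with norms at most $C\|(v,v')\|$.

Let $\mathsf P,\mathsf P'$ be the orthogonal projections onto $T(\Ran\pi)$ and $T'(\Ran\pi')$. Apart from the factors $(2\rho)^{-1}$ and $(2r)^{-1}$ in its two components, the map $(\mathsf P\oplus\mathsf P')D\Phi\,G^{-1}$ is
$$
(v,v')\mapsto\bigl(\mathsf PT(v+w),\ \mathsf P'T'(v'+w')-\mathsf P'T(v+w)\bigr).
$$
We apply $\mathsf P'$ to the first component and add the result to the second. This preserves the determinant and gives
$$
(v,v')\mapsto(Tv,T'v')+\bigl(\mathsf PTw,\ \mathsf P'T'w'-\mathsf P'(1-\mathsf P)Tw\bigr).
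$$
By~\eqref{good}, the second term has norm at most $Ce^{-amn}\|(v,v')\|$. For $j\le K$ and $n\ge\max(n_1,2)$, we also have
$$
\sigma_j(T\pi)\ge\sigma_j(T)-e^{-amn}\ge\tfrac12\sigma_j(T)\ge\tfrac n2e^{-amn},
$$
and the same holds for $T'\pi'$. The second term is therefore a perturbation of the first of relative size $C/n$, where $C$ does not depend on $n_0$. We fix $n_0\ge\max(n_1,2)$ so that $C/n_0\le\frac12$. Since orthogonal projections do not increase volume, the last inequality in~\eqref{good} gives
\begin{equation}\label{jac}
\Jac\Phi(\xi)\ge C^{-1}(\rho r)^{-K}e^{2mn(\Lambda_K-\e)}\quad\text{for }\xi\in\Xi .
\end{equation}

{\it Step 3. Splitting into classes.} For $\xi\in\Xi$, let $\beta_j,\beta_j'$ be the defects of the $j^{\rm th}$ blocks of the two trajectories after time $t$, and let $b_j=\max(\beta_j,\beta_j')$. Let $\EE$ be the set of $j\in[1,n]$ such that $b_j>0$, or $j>n-n_0$, or the index $N-n+j$ is bad for one of the trajectories. Both $x_t$ and $y_t$ are tame, non-zero defects are at least $m$, and $\GG_N^2$ occurs. It follows that
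\begin{equation}\label{exc}
\sum_{j=1}^nb_j\le2\e mn,\qquad \#\EE\le4\e n+n_0 .
\end{equation}

Apply Proposition~\ref{cover} at time $t$, with $Y=S(X\times\KK)$ and $\rho_0=\delta$. We split $\Xi$ according to the set $Z$ containing $x^0(\xi)$, the sequence $(\beta_j')$, and the set $\EE$. There are at most $2^{n+\e mn}$ such sequences and $2^n$ such sets. The number of classes is thus at most
\begin{equation}\label{classes}
Ce^{mn(P(a)+6\e)} .
\end{equation}
Fix a class $\Xi'$ and a point $\bar\xi\in\Xi'$, and put $\bar x^j=x^j(\bar\xi)$. By the definition of $\tau$, we have $\|y^j-x^j\|<\delta$ on $\Xi'$ for $j\in[1,n]\setminus\EE$. Consequently, on $\Xi'$,
\begin{gather}
\|z_j-(\bar x^j,\bar x^j)\|\le3\delta\quad\text{for } j\in[1,n]\setminus\EE,\label{tube}\\
\|x^n-\bar x^n\|\le\rho,\qquad\|y^n-x^n\|\le r.\label{end}
\end{gather}

{\it Step 4. Reparametrisation.} A {\it $j$-chart\/} is a $C^s$ map $\psi:I^q\to\R^q$ whose image meets $\Xi'$ and which satisfies $[z_j\circ\psi]\le3\delta$. The set $\Xi'$ is covered by the images of $C$ affine $0$-charts. Given a $(j-1)$-chart $\psi$, we now cover $\Xi'\cap\psi(I^q)$ by $j$-charts. Maps whose images miss $\Xi'$ are always discarded.

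By~\eqref{delta}, the image of $z_{j-1}\circ\psi$ has diameter at most $3\delta\sqrt q\le e^{-m^2}$. Suppose that $\beta_j=0$. By~\eqref{kappa}, on the image of $x^{j-1}\circ\psi$ the map taking $x^{j-1}$ to $x^j$ has first derivative bounded by $M+1$ and derivatives of orders $2,\dots,s$ bounded by $e^{m^2}$. The chain rule gives
\begin{equation}\label{onestep}
[x^j\circ\psi]\le3\delta(M+1)+c\,e^{m^2}\delta^2\le cM\delta .
\end{equation}
The same bound holds for $y^j\circ\psi$ if $\beta_j'=0$.

If $j\notin\EE$, both bounds are available. We apply Lemma~\ref{yomdin} to
$$
g=(3\delta)^{-1}\bigl(z_j\circ\psi-(\bar x^j,\bar x^j)\bigr).
$$
In view of~\eqref{tube}, this produces at most $cM^{q/s}$ $j$-charts covering $\Xi'\cap\psi(I^q)$.

If $j\in\EE$, we subdivide by the factor $R=cMe^{b_j}$, with a large $c$. A component with zero defect is controlled by~\eqref{onestep}. For a component with defect $\beta>0$, the image of a subcube at stage $j-1$ has diameter at most $e^{-\beta}$. Thus~\eqref{kappa} applies on each subcube that we keep, and the seminorm of this component at stage $j$ is at most $ce^{\beta}\delta/R$. We obtain at most $c(Me^{b_j})^q$ $j$-charts.

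Recall that $c\le e^{\e m}$ and $1/s\le\e$. By~\eqref{exc}, the number of $n$-charts covering $\Xi'$ is at most
\begin{equation}\label{charts}
C\,c^n\,M^{qn/s}\,M^{q(4\e n+n_0)}\,e^{2q\e mn}\le Ce^{O(\e)mn}.
\end{equation}

{\it Step 5. Completion of the proof.} For an $n$-chart $\psi$, the map $g=\Phi\circ\psi-(\bar x^n/2\rho,0)$ satisfies $[g]\le(\rho r)^{-1}$. By~\eqref{end}, we have $\|g\|\le1$ on $\psi^{-1}(\Xi')$. Lemma~\ref{yomdin} allows us to replace $\psi$ by at most $c(\rho r)^{-q/s}$ maps $\tilde\psi$ with $[\Phi\circ\tilde\psi]\le1$. For each of them, the area formula gives
$$
\int_{\tilde\psi(I^q)}\Jac\Phi\le\int_{I^q}\Jac(\Phi\circ\tilde\psi)\le1 .
$$
Summing over all maps and all classes, and using~\eqref{classes} and~\eqref{charts}, we get
$$
\int_\Xi\Jac\Phi\le C(\rho r)^{-q\e}e^{mn(P(a)+O(\e))}.
$$
Finally, $\rho^Ke^{mnP(a)}=e^{mn(\Lambda_K+O(\e))}$ and $\rho^{-q\e}=e^{O(\e)mn}$. Comparison with~\eqref{jac} yields
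$$
\Leb(\Xi)\le Cr^{K-q\e}e^{-mn(\Lambda_K-O(\e))},
$$
which proves~\eqref{key}. \qed

\section{Two auxiliary results}\label{s3}

\subsection{Proof of Proposition~\ref{cover}}\label{s3.1}
We partition $Y$ into $C$ Borel sets of diameter at most $\rho_0$ and split the tame points further according to $(\beta_1,\dots,\beta_n)$. The number of sequences of $n$ non-negative integers with sum at most $\e mn$ does not exceed $2^{n+\e mn}\le e^{2\e mn}$. Fix a sequence that occurs, and put
$$
\rho_i=\rho_0\exp\bigl(-ami+(1+a)(\beta_1+\dots+\beta_i)\bigr)\le\rho_0e^{-a'mi}\le\delta .
$$
Suppose that the image $V$ of one of our sets at time $(i-1)m$ has diameter at most $\rho_{i-1}$. It suffices to split it into at most $e^{m(P(a)+\e)}$ Borel parts whose images at time $im$ have diameter at most $\rho_i$.

If $\beta_i>0$, then $\beta_i\ge m$, so that $e^{\beta_i}\rho_{i-1}\le\rho_i\le1$. By~\eqref{kappa}, no splitting is needed.

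If $\beta_i=0$, fix $v\in V$ and let $T$ be the derivative at $v$ of the map over the $i^{\rm th}$ block. The set $T(V-v)$ lies in an ellipsoid with semi-axes $\rho_{i-1}\sigma_j(T)$. Cut each of the first $K=K(a)$ axes into intervals of length $\rho_{i-1}e^{-am}/(4K)$. By~\eqref{regular}, this gives at most $e^{m(P(a)+\e)}$ pieces, each of diameter at most $\frac12\rho_{i-1}e^{-am}$. By Taylor's formula, \eqref{kappa} and~\eqref{delta}, the images of the corresponding parts of $V$ have diameter at most
$$
\tfrac12\rho_{i-1}e^{-am}+e^{m^2}\rho_{i-1}^2\le\rho_{i-1}e^{-am}=\rho_i .
$$
The proposition follows by induction on $i$. \qed

\subsection{Proof of Lemma~\ref{yomdin}}\label{s3.2}
We use the Yomdin--Gromov algebraic lemma~\cite{Gr87}, complete proofs of which are given in~\cite{PW06,Bu08}:

\smallskip\noindent
{\sl A semialgebraic subset of $[-2,2]^p$ of dimension at most $q$ is the union of the images of at most $c$ maps $\varphi:I^q\to\R^p$ of class $C^s$ with $[\varphi]\le1$. The constant $c$ depends only on $p,q,s$ and on the number and degrees of the polynomials defining the set.}

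\smallskip
Subdivide by the factor $cL^{1/s}$. On each of the resulting cubes, rescaled to $I^q$, we have $g=g_0+g_1$. Here $g_0$ is the Taylor polynomial of degree $s-1$ at the centre, while $\sup\|g_1\|\le1$ and $[g_1]\le1$. The values of $g_0$ lie in the span of its coefficients, which is a Euclidean space of dimension bounded in terms of $q$ and $s$. We apply the algebraic lemma to
$$
\{(\xi,g_0(\xi)):\xi\in I^q,\ \|g_0(\xi)\|^2\le4\}.
$$
The maps obtained have the form $(\psi,g_0\circ\psi)$, and the images of the maps $\psi$ cover $\{\|g\|\le1\}$. By the chain rule, $[g\circ\psi]\le[g_0\circ\psi]+[g_1\circ\psi]\le c$. One more subdivision, by the factor $c$, completes the proof. \qed

\section{Application to the Navier--Stokes system}\label{s4}
We now prove Theorem~\ref{MT} by checking (H$_1$)--(H$_4$) for Example~\ref{ex}. We write $Q(u,v)=B(u,v)+B(v,u)$ and denote by $\|\cdot\|_1$ the $H^1$ norm. The standard facts on~\eqref{NS} used below can be found in~\cite[Chapter~2]{KS12}.

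\subsection{Regularity, integrability and decomposability}
Hypothesis (H$_4$) is the L\'evy--Ciesielski expansion of Brownian motion in the Faber--Schauder basis.

For $W\in E$, put $\zeta=\sum_iW_if_i$. The function $\tilde u=u-\zeta$ is the unique solution of
$$
\partial_t\tilde u+\nu A(\tilde u+\zeta)+B(\tilde u+\zeta)=f_0,\qquad\tilde u(0)=u_0,
$$
in $L^2(0,1;H^1)\cap W^{1,2}(0,1;H^{-1})$. This equation is polynomial in $(\tilde u,u_0,W)$, and its linearisation in $\tilde u$ is uniquely solvable. By the implicit function theorem, $S$ is smooth; cf.~\cite[Section~7.3]{KNS}. By parabolic regularity, $\tilde u$ is a $C^1$ function of $t\in(0,1]$ with values in every Sobolev space, and $D_uS$ maps $H$ boundedly into $H^1$. This proves (H$_1$).

Let $U=U(u_0,W)=\int_0^1\|u\|_1^2\,\dd t$ and $\mathcal Y=C([0,1];H)\cap L^2(0,1;H^1)$. By Ladyzhenskaya's and Gronwall's inequalities, solutions of $\partial_tv+\nu Av+Q(u,v)=g$ satisfy
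\begin{equation}\label{lin}
\|v\|_{\mathcal Y}\le Ce^{CU}\bigl(\|v(0)\|+\|g\|_{L^2(0,1;H^{-1})}\bigr).
\end{equation}
Each derivative of $u$ with respect to $u_0$ solves such an equation, where $g$ is a sum of terms $-B(v',v'')$ formed from derivatives of lower order. Since $\|B(v',v'')\|_{L^2(0,1;H^{-1})}\le C\|v'\|_{\mathcal Y}\|v''\|_{\mathcal Y}$, induction gives $\|D^i_uS(u_0,W)\|\le C_ie^{C_iU}$.

The difference of two solutions with the same $W$ also satisfies~\eqref{lin}, with $g=0$. Hence $U(u_0',W)\le2U+2$ whenever $\|u_0'-u_0\|\le C^{-1}e^{-CU}$, and we can take $R_s=C_se^{C_sU}$ with a large $C_s$. The energy inequality shows that $\mu$ has a finite second moment and that $U\in L^1(\mu\otimes\ell)$. This proves (H$_2$).

\subsection{Observable paths and controllability of the pair}

\begin{definition}
A path $W\in E$ is {\it observable\/} if it is H\"older continuous with exponent $\frac13$ and, for every rational $t\in(0,1)$ and every $b\in\R^d\setminus\{0\}$,
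$$
\limsup_{t'\downarrow t}\,(t'-t)^{-2/3}\,|\langle b,W(t')-W(t)\rangle|=\infty .
$$
\end{definition}

Almost every Brownian path is observable. Indeed, fix $t$ and a ball in $\R^d$. By Blumenthal's zero--one law, the vectors $\sqrt n\,(W(t+1/n)-W(t))$ almost surely visit that ball infinitely often. It remains to take all rational $t$ and all rational balls. We let $E_0$ be a Borel set of full measure consisting of observable paths.

Let $\mathfrak g$ be the Lie algebra generated by the linear operators $Q(e,\cdot)$, where $e\in H$ runs over the trigonometric polynomials. The following result is proved in Section~\ref{s4.3}.

\begin{proposition}\label{algebra}
Let $v,p\in H$ be smooth, and let $(Lv,p)=0$ for all $L\in\mathfrak g$. Then $v=0$ or $p=0$.
\end{proposition}

We use it to verify (H$_3$). Fix $W\in E_0$ and two solutions $u,u'$ driven by $W$. In the variables $z=(w,v)$, where $w=\frac12(u+u')$ and $v=u'-u$, the equations become $\dd z=F(z)\,\dd t+\sum_ig_i\,\dd W_i$, with
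$$
F(z)=\bigl(f_0-\nu Aw-B(w)-\tfrac14B(v),\ -\nu Av-Q(w,v)\bigr),\qquad g_i=(f_i,0).
$$

{\it Step 1. Duality.} Let $p(1)\in H\times H$ be orthogonal to the image of the derivative of $z(1)$ with respect to $W$. Let $p=(p_1,p_2)$ solve the backward equation $\partial_tp=-DF(z)^*p$ with this terminal value. It is continuous in $H\times H$ on $(0,1]$ and is $C^1$ on $(0,1)$ with values in every Sobolev space. For any variation $\chi\in E$ with $\dot\chi\in C_0^\infty(0,1)$, we have $\sum_i\int_0^1(g_i,p(t))\dot\chi_i(t)\,\dd t=0$. Hence $(g_i,p(t))=0$ for all $i$ and $t$.

Consider the polynomial vector fields on the Fr\'echet space of smooth pairs $z$, that is, the finite sums of continuous multilinear maps evaluated at $(z,\dots,z)$. Let $\mathfrak N$ be the space of those fields $V$ for which
$$
\bigl(V(z(t)),p(t)\bigr)=0\quad\text{for }0<t<1 .
$$
We have just seen that $g_i\in\mathfrak N$.

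\smallskip
{\it Step 2. Invariance under brackets.} Let $V\in\mathfrak N$. The functions $p$ and $z-\sum_iW_ig_i$ are $C^1$, and $W$ is $\frac13$-H\"older. Subtracting the above relations at times $t'$ and $t$, we get
$$
\sum_i\bigl(DV(z(t))g_i,p(t)\bigr)\bigl(W_i(t')-W_i(t)\bigr)=O(|t'-t|^{2/3}).
$$
By observability, the coefficients vanish for rational $t$, and by continuity they vanish for all $t$. Thus $DV\,g_i\in\mathfrak N$. Iterating this and using that $V$ is a polynomial, we obtain
$$
\Bigl(V\bigl(z(t)+\textstyle\sum_ib_ig_i\bigr),p(t)\Bigr)=0\quad\text{for all } b\in\R^d,\ 0<t<1 .
$$
Take $b=W(t_0)-W(t)$. The argument of $V$ is then a $C^1$ function of $t$, with derivative $F(z(t))$. Differentiation at $t=t_0$ shows that $DV\,F-DF\,V\in\mathfrak N$.

So $\mathfrak N$ is invariant under brackets with $F$ and with the $g_i$. By the Jacobi identity, it contains the ideal $\mathfrak I$ generated by the $g_i$ in the Lie algebra generated by $F,g_1,\dots,g_d$.

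\smallskip
{\it Step 3. Saturation.} If a constant field $(e,0)$ belongs to $\mathfrak I$, then taking its bracket with $F$ shows that
$$
V_e(w,v)=\bigl(\nu Ae+Q(e,w),\ Q(e,v)\bigr)\in\mathfrak I .
$$
A further bracket with a constant field $(e',0)\in\mathfrak I$ gives $(Q(e,e'),0)\in\mathfrak I$. A vector space that contains the fields~\eqref{modes} and is closed under $Q$ contains all the trigonometric polynomials in $H$; see~\cite[Proposition~4.4]{HM06} and~\cite[Section~6]{KNS}. Hence $(e,0)$ and $V_e$ belong to $\mathfrak I$ for every such polynomial $e$. In particular, $p_1\equiv0$. Applied with $u=u'$, this proves the first part of (H$_3$).

The second component of $V_e$ is linear in $v$ and does not depend on $w$. The second components of the iterated brackets of the fields $V_e$ therefore span $\{Lv:L\in\mathfrak g\}$. As $p_1\equiv0$, we conclude that $(Lv(t),p_2(t))=0$ for all $L\in\mathfrak g$ and $0<t<1$. If $v(1)\ne0$, then $v(t)\ne0$ for $t$ close to $1$, and Proposition~\ref{algebra} gives $p_2(t)=0$ for these $t$. Thus $p(1)=0$, which proves the second part of (H$_3$).

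\subsection{Proof of Proposition~\ref{algebra}}\label{s4.3}
We complexify $H$ and $\mathfrak g$ and extend the inner product bilinearly. In this subsection, $a,b,k,l$ denote elements of $\Z^2\setminus\{0\}$. Let $\varphi_l$ be the divergence-free field with zero mean and vorticity $e^{i\langle l,x\rangle}$. Put $\gamma_l=|l|^{-2}$ and $k\wedge l=k_1l_2-k_2l_1$. The operators $L_k=Q(\varphi_k,\cdot)\in\mathfrak g$ act by
$$
L_k\varphi_l=\Gamma(k,l)\varphi_{k+l},\qquad \Gamma(k,l)=(k\wedge l)(\gamma_k-\gamma_l).
$$
Terms containing the index $0$ are understood to be zero. Let $E_{ab}$ be the matrix unit that takes $\varphi_b$ to $\varphi_a$.

Let $\mathfrak B$ be the algebra of matrices $(L_{ab})$ whose entries grow at most polynomially and vanish unless $a-b$ lies in a finite set. Let $\mathfrak a$ be the space of $L\in\mathfrak B$ such that $(L'v,p)=0$ for $L'=L$ and for all iterated commutators $L'$ of $L$ with elements of $\mathfrak g$. Then $\mathfrak g\subset\mathfrak a$ and $[\mathfrak g,\mathfrak a]\subset\mathfrak a$. Since $v$ and $p$ are smooth, $\mathfrak a$ is closed under entrywise limits that are dominated by an element of $\mathfrak B$.

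We shall prove that $E_{ab}\in\mathfrak a$ whenever $a\ne b$. This is sufficient. Indeed, writing $v=\sum_bv_b\varphi_b$, we then have $v_b\,(\varphi_a,p)=0$ for $a\ne b$. If some $v_b$ is non-zero, then $(\varphi_a,p)=0$ for all $a\ne b$. As $p$ is real, the case $a=-b$ gives $(\varphi_b,p)=0$ as well, so that $p=0$.

\smallskip
{\it Step 1. Diagonal elements.} The commutator $D_k=[L_k,L_{-k}]$ is diagonal, with entries
$$
d_k(l)=(k\wedge l)^2(\gamma_l-\gamma_k)(\gamma_{l+k}-\gamma_{l-k})\quad\text{for } l\ne\pm k,\qquad d_k(\pm k)=0 .
$$
For fixed $k$, this function of $l$ is odd. It is also bounded, because $(k\wedge l)^2\gamma_{l\pm k}\le|k|^2$.

Choose one vector from each pair $\pm l$. We claim that the corresponding functions $k\mapsto d_k(l)$ are linearly independent. They are rational in $k$, so a finite linear relation on the lattice extends to all $k\in\R^2$ outside a finite set. For $k=l+y$ with $y\to0$, we have
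$$
d_k(l)=-2|l|^{-4}\,\frac{(y\wedge l)^2\langle y,l\rangle}{|y|^2}+O(|y|^2).
$$
The leading term is homogeneous of degree one and is not linear. Thus $d_k(l)$ is not differentiable at $k=l$, whereas $d_k(l')$ is smooth there for $l'\ne\pm l$. The claim follows.

\smallskip
{\it Step 2. Separation of weights.} We have $[D_k,E_{ab}]=(d_k(a)+d_k(-b))E_{ab}$. Call the function $k\mapsto d_k(a)+d_k(-b)$ the {\it weight\/} of the position $(a,b)$. By Step~1, if $a\ne b$, the only positions with the same weight as $(a,b)$ are $(a,b)$ and $(-b,-a)$.

If $L\in\mathfrak a$, then the matrix obtained by keeping only the entries of a given weight also belongs to $\mathfrak a$. To see this, fix $k$ and $x_0\in\R$. For large $R$, the polynomials $(1-(x-x_0)^2/R^2)^j$ converge boundedly, as $j\to\infty$, to the indicator of $x_0$ on the bounded set of the numbers $d_k(a)-d_k(b)$. Applying these polynomials of $[D_k,\cdot\,]$ to $L$, we remove the entries whose weight at $k$ differs from $x_0$. We do this for each $k$ in turn and pass to the limit once more.

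Now take $a=(1,1)$, $b=(2,0)$ and $k=a-b$. The part of $L_k$ having the weight of $(a,b)$ is
$$
\Gamma(k,b)E_{ab}+\Gamma(k,-a)E_{-b,-a}.
$$
Here $\Gamma(k,b)\ne0$, while $\Gamma(k,-a)=0$ because $|k|=|a|$. Hence $E_{ab}\in\mathfrak a$ for this pair.

\smallskip
{\it Step 3. Propagation.} Write $l\to l'$ if $\Gamma(l'-l,l)\ne0$, that is, if $l\wedge l'\ne0$ and $|l'-l|\ne|l|$. For any $E_{ab}\in\mathfrak a$, we have
$$
[L_k,E_{ab}]=\Gamma(k,a)E_{a+k,b}-\Gamma(k,b-k)E_{a,b-k}\in\mathfrak a .
$$
If $a\ne-b$ and $a+k\ne b$, the two terms have different weights, so that each of them belongs to $\mathfrak a$. Thus, for $a\ne-b$, we may pass from $E_{ab}$ to $E_{a'b}$ if $a\to a'$ and $a'\ne b$, and to $E_{ab'}$ if $b'\to b$ and $b'\ne a$.

Let $(a,b)$ be the pair found in Step~2, and let $a'\ne b'$ be arbitrary. By avoiding finitely many lines, circles and points, we can choose lattice vectors $l$ and then $l'$ such that
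$$
b'\to l\to b,\qquad a\to l'\to a',\qquad l'\notin\{\pm b,\pm l,\pm b'\}.
$$
We obtain successively $E_{l'b},E_{l'l},E_{l'b'},E_{a'b'}\in\mathfrak a$. This proves Proposition~\ref{algebra}, and with it Theorem~\ref{MT}. \qed

\addcontentsline{toc}{section}{Bibliography}
\begin{thebibliography}{LLL26}

\bibitem[BP24]{BP24} J.~Bedrossian and S.~Punshon-Smith, \emph{Chaos in stochastic 2d Galerkin--Navier--Stokes}, Comm. Math. Phys. \textbf{405} (2024).

\bibitem[BY17]{BY17} A.~Blumenthal and L.-S.~Young, \emph{Entropy, volume growth and SRB measures for Banach space mappings}, Invent. Math. \textbf{207} (2017), 833--893.

\bibitem[Bu08]{Bu08} D.~Burguet, \emph{A proof of Yomdin--Gromov's algebraic lemma}, Israel J. Math. \textbf{168} (2008), 291--316.

\bibitem[Bu20]{Bu20} D.~Burguet, \emph{Entropy of physical measures for $C^\infty$ dynamical systems}, Comm. Math. Phys. \textbf{375} (2020), 1201--1222.

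\bibitem[CF85]{CF85} P.~Constantin and C.~Foias, \emph{Global Lyapunov exponents, Kaplan--Yorke formulas and the dimension of the attractors for 2D Navier--Stokes equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 1--27.

\bibitem[De98]{De98} A.~Debussche, \emph{Hausdorff dimension of a random invariant set}, J. Math. Pures Appl. \textbf{77} (1998), 967--988.

\bibitem[DO80]{DO80} A.~Douady and J.~Oesterl\'e, \emph{Dimension de Hausdorff des attracteurs}, C. R. Acad. Sci. Paris \textbf{290} (1980), 1135--1138.

\bibitem[ER85]{ER85} J.-P.~Eckmann and D.~Ruelle, \emph{Ergodic theory of chaos and strange attractors}, Rev. Modern Phys. \textbf{57} (1985), 617--656.

\bibitem[Fa88]{Fa88} K.~Falconer, \emph{The Hausdorff dimension of self-affine fractals}, Math. Proc. Cambridge Philos. Soc. \textbf{103} (1988), 339--350.

\bibitem[FS13]{FS13} P.~Friz and A.~Shekhar, \emph{Doob--Meyer for rough paths}, Bull. Inst. Math. Acad. Sin. \textbf{8} (2013), 73--84.

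\bibitem[Gr87]{Gr87} M.~Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque \textbf{145--146} (1987), 225--240.

\bibitem[HM06]{HM06} M.~Hairer and J.~C.~Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. \textbf{164} (2006), 993--1032.

\bibitem[HM08]{HM08} M.~Hairer and J.~C.~Mattingly, \emph{Spectral gaps in Wasserstein distances and the 2D stochastic Navier--Stokes equations}, Ann. Probab. \textbf{36} (2008), 2050--2091.

\bibitem[KY79]{KY79} J.~L.~Kaplan and J.~A.~Yorke, \emph{Chaotic behavior of multidimensional difference equations}, Lecture Notes in Math., vol.~730, Springer, 1979, 204--227.

\bibitem[Ki86]{Ki86} Y.~Kifer, \emph{Ergodic Theory of Random Transformations}, Birkh\"auser, 1986.

\bibitem[KNS20]{KNS} S.~Kuksin, V.~Nersesyan, and A.~Shirikyan, \emph{Exponential mixing for a class of dissipative PDEs with bounded degenerate noise}, Geom. Funct. Anal. \textbf{30} (2020), 126--187.

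\bibitem[KS12]{KS12} S.~Kuksin and A.~Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, 2012.

\bibitem[Le81]{Le81} F.~Ledrappier, \emph{Some relations between dimension and Lyapounov exponents}, Comm. Math. Phys. \textbf{81} (1981), 229--238.

\bibitem[LY88a]{LY88a} F.~Ledrappier and L.-S.~Young, \emph{Entropy formula for random transformations}, Probab. Theory Related Fields \textbf{80} (1988), 217--240.

\bibitem[LY88b]{LY88b} F.~Ledrappier and L.-S.~Young, \emph{Dimension formula for random transformations}, Comm. Math. Phys. \textbf{117} (1988), 529--548.

\bibitem[LS13]{LS13} Z.~Li and L.~Shu, \emph{The metric entropy of random dynamical systems in a Hilbert space: characterization of invariant measures satisfying Pesin's entropy formula}, Discrete Contin. Dyn. Syst. \textbf{33} (2013), 4123--4155.

\bibitem[LLL26]{LLL26} Z.~Lian, R.~Liu, and K.~Lu, \emph{Unique ergodicity for the projective process of the 2D Navier--Stokes equation with nondegenerate noise}, arXiv:2608.18075 (2026).

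\bibitem[MP06]{MP06} J.~C.~Mattingly and \'E.~Pardoux, \emph{Malliavin calculus for the stochastic 2D Navier--Stokes equation}, Comm. Pure Appl. Math. \textbf{59} (2006), 1742--1790.

\bibitem[PW06]{PW06} J.~Pila and A.~J.~Wilkie, \emph{The rational points of a definable set}, Duke Math. J. \textbf{133} (2006), 591--616.

\bibitem[PR26]{PR26} S.~Punshon-Smith and T.~Rosati, \emph{Unique ergodicity of projective cocycles over the 2D stochastic Navier--Stokes equations}, arXiv:2609.01697 (2026).

\bibitem[Ru82]{Ru82} D.~Ruelle, \emph{Characteristic exponents and invariant manifolds in Hilbert space}, Ann. of Math. \textbf{115} (1982), 243--290.

\bibitem[Th87]{Th87} P.~Thieullen, \emph{Fibr\'es dynamiques asymptotiquement compacts. Exposants de Lyapounov. Entropie. Dimension}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{4} (1987), 49--97.

\bibitem[Yo87]{Yo87} Y.~Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987), 285--300.

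\end{thebibliography}
\end{document}
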